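# The variational principle for Hausdorff dimension on surfaces: true in $C^\infty$, false in $C^r$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine whether the Hausdorff dimension of a two-dimensional expanding repeller is the supremum of the dimensions of its ergodic measures. For every finite $r$ we construct a planar $C^r$ repeller for which it is not. For every $C^\infty$ surface repeller we prove that it is. Even in class $C^\infty$, the supremum need not be attained. We also construct planar $C^r$ repellers whose box dimension does not exist.

## 1. Introduction

Let $U$ be an open subset of a Riemannian manifold $M$, and let $F:U\to M$ be $C^1$. An infinite compact set $K\subset U$ is a *repeller* if $F^{-1}(K)=K$, the map $F|_K$ is topologically mixing, and $\|DF(z)v\|>\|v\|$ for $z\in K$ and $v\ne0$. Put
$$\dim\nu=\inf\{\dim_HA:\nu(A)=1\},\qquad \dim_DK=\sup\{\dim\nu:\ \nu\text{ ergodic for }F|_K\}.$$
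The basic questions are whether the *variational principle* $\dim_DK=\dim_HK$ holds, and whether the supremum is attained. Gatzouras and Peres [GP] conjectured that an ergodic measure of full dimension always exists and is unique.

**Previous results.** A measure of full dimension exists for conformal repellers [Rue, GP], for the classical self-affine carpets [Bed, McM, LG, Bar], for invariant sets of diagonal toral endomorphisms [KP], and for certain nonlinear skew products [Luz]. Barral and Feng [BF] disproved uniqueness.

Das and Simmons [DS] disproved the variational principle in dimensions three and higher, and asked what happens in dimension two. There it was known for strongly irreducible affine systems [BHR, MSh]; see also [MSe] for related questions about affine systems. Recently Li, Pan, Tong and Xu [LPTX] treated generic surface repellers, and dominated ones whose strong direction depends on the past. The general two-dimensional problem remained open. Banaji [Ban] records it as open even for self-affine sets.

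**New results.**

**Theorem A.** *For every integer $r\ge1$ there is a $C^r$ repeller $K\subset\mathbb R^2$, conjugate to a full shift, with*
$$\dim_DK<\dim_HK .$$
*In fact, one Borel subset of $K$ of strictly smaller dimension carries every invariant measure. There is also a $C^r$ repeller in $\mathbb R^2$, conjugate to a full shift, whose lower and upper box dimensions differ.*

**Theorem B.** *Every repeller of a $C^\infty$ map of a surface satisfies $\dim_DK=\dim_HK$.*

**Theorem C.** *There are $C^\infty$ expanding maps of $\mathbb T^2$, arbitrarily $C^\infty$-close to $(x,y)\mapsto(3x,2y)$, with a repeller that is conjugate to the full $2$-shift and carries no ergodic measure of full dimension.*

Theorem B assumes no domination, irreducibility, genericity or separation of projections. In particular, it covers every strongly separated planar self-affine set. We do not treat overlapping self-affine sets.

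Non-existence of box dimension was known for planar invariant sets that are not repellers [Jur], and for repellers in dimension at least four [Ban]. The contrast between Theorems A and B parallels the one for measures of maximal entropy [Mis, New], although the mechanism is different.

The proofs of Theorems A and C use only classical tools. The proof of Theorem B also uses a theorem from the preprint [LPTX], stated in §3.1. Notation is local to each section, and $\sigma$ always denotes the shift.

## 2. Proof of Theorem A

The set will be a modification of a horizontal self-similar Cantor set. A function that is flat on the set copies digits of $x$ into $y$. The copies then contract slowly, and a shear returns them to $x$ at a much larger scale than the originals. A run of $m$ special symbols allows $O(m)$ digits to be copied.

For an invariant measure, runs near time $n$ have length $o(n)$, so the gain is negligible. A non-invariant measure can gain at every scale. The use of measures that repeat on geometrically growing time scales comes from [DS].

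### 2.1 Construction

Put
$$p=r+1,\quad Q=24p,\quad L=50p^2,\quad R=12QL,\quad N=4^{4L(L+2)},$$
$$B=10N,\qquad \eta=B^{-2},\qquad\lambda=\eta^L,\qquad d_0=\frac{\log N}{\log(1/\lambda)} .$$
The alphabet consists of the *digits* $0,\dots,N-1$ and three further symbols $\mathsf g=N$, $\mathsf s=N+1$, $\mathsf c=N+2$. Let $\Sigma$ be the one-sided full shift. Let $v_i=\eta$ for digits $i$, and $v_i=\lambda^R$ otherwise. Set
$$A_i=\begin{pmatrix}\lambda&0\\0&v_i\end{pmatrix}\quad(i\neq\mathsf c),\qquad A_{\mathsf c}=\begin{pmatrix}\lambda&\lambda\\0&v_{\mathsf c}\end{pmatrix}.$$
These matrices have norm at most $\eta$.

Fix a set $\mathcal M\subset\{1,2,4,8,\dots\}$. If $\omega=\mathsf s^m\mathsf c\,u_1u_2\cdots$ with $m\in\mathcal M$, let $\ell\le Qm$ be maximal such that $u_1,\dots,u_\ell$ are digits, and put
$$\Phi(\omega)=\sum_{j=1}^{\ell}u_j\lambda^{p(m+j)}.$$
For all other $\omega$ put $\Phi(\omega)=0$. An occurrence of $\mathsf g\mathsf s^m\mathsf c$ with $m\in\mathcal M$ is a *seed of size $m$*. Its position is that of its $\mathsf g$, and it *reads* the $\ell$ digits that follow it.

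Define
$$\pi(\omega)=\sum_{n\ge1}A_{\omega_1}\cdots A_{\omega_{n-1}}\binom{\omega_n/B}{\mathbf 1_{\omega_n=\mathsf g}\,\Phi(\sigma^n\omega)}.\tag{2.1}$$
Its coordinates are
$$x(\omega)=\sum_{n\ge1}\frac{\lambda^{n-1}\omega_n}{B}+\sum_{n:\,\omega_n=\mathsf c}\lambda^ny(\sigma^n\omega),\qquad y(\omega)=\sum_{n:\,\omega_n=\mathsf g}v_{\omega_1}\cdots v_{\omega_{n-1}}\Phi(\sigma^n\omega).\tag{2.2}$$
Both lie in $[0,1/4]$. Hence
$$x(\omega)\in[\omega_1/B,\ \omega_1/B+\lambda].\tag{2.3}$$

**Lemma 2.1.** *The function $\Phi$ is continuous, and $|\Phi(\omega)-\Phi(\omega')|\le N(4B)^p|x(\omega)-x(\omega')|^p$.*

*Proof.* In the formula for $y$, a seed of size $m$ contributes digits at powers of $\eta$ between $V\lambda$ and $V\lambda^{p(Q+1)m}$, where $V$ is its prefactor. Every later prefactor is at most $V\lambda^{Rm}$. So different seeds occupy different places, and $y(\omega)=\sum_{k\ge1}d_k\eta^k$ with all $d_k\in\{0,\dots,N-1\}$. Therefore a nonzero difference of two values of $y$ has modulus in $[\eta^e/2,N\eta^e]$ for some integer $e$.

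Suppose $\Phi(\omega)\neq\Phi(\omega')$, and let $k$ be the length of the longest common prefix. That prefix is either $\mathsf s^k$, or $\mathsf s^m\mathsf c$ followed by $k-m-1$ digits. In both cases $|\Phi(\omega)-\Phi(\omega')|\le N\lambda^{pk}$, which proves continuity. Moreover,
$$x(\omega)-x(\omega')=\lambda^k(\xi+\zeta),\qquad \xi=x(\sigma^k\omega)-x(\sigma^k\omega').$$
Here $\zeta=0$ in the first case, and $\zeta=\lambda^{m+1-k}\big(y(\sigma^{m+1}\omega)-y(\sigma^{m+1}\omega')\big)$ in the second.

By (2.3), $1/(2B)\le|\xi|\le1/4$. By the first paragraph, either $|\zeta|\le N\eta=1/(10B)$ or $|\zeta|\ge1/2$. Thus $|\xi+\zeta|\ge1/(4B)$. ∎

By Whitney's extension theorem, $\Phi=\varphi\circ x$ for some $\varphi\in C^r(\mathbb R)$ whose derivatives of orders $1,\dots,r$ vanish on $x(\Sigma)$. Define $C^r$ diffeomorphisms of the plane by
$$f_i(x,y)=A_i\binom xy+\binom{i/B}{\mathbf 1_{i=\mathsf g}\,\varphi(x)}.$$
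Then $\pi(i\omega)=f_i(\pi\omega)$. Let $K=\pi(\Sigma)$, and let $F=f_i^{-1}$ on the strip $|x-i/B|<1/(3B)$.

These strips are disjoint, and the $i$-th contains $f_i(K)$ by (2.3). Hence $F^{-1}(K)=K$, and $\pi$ conjugates $\sigma$ to $F|_K$. On $f_i(K)$ we have $DF=A_i^{-1}$. So $K$ is a $C^r$ repeller.

### 2.2 The upper bound

Let $\Sigma_n$ be the set of sequences with no seed of size in $(n/R,n]$ at any position $\le(L+1)n$.

**Lemma 2.2.** *For $n\ge2$, the set $\pi(\Sigma_n)$ can be covered by $N^{(1+1/(2L))n}$ balls of radius $O(\lambda^n)$.*

*Proof.* Given $\omega\in\Sigma_n$, let $n'>n$ be minimal with $v_{\omega_{n+1}}\cdots v_{\omega_{n'}}\le\lambda^n$. Then $n'\le(L+1)n$, and fewer than $n/R$ non-digits lie strictly between $n$ and $n'$.

Each of the following contributes $O(\lambda^n)$ to (2.1):

- the translations $\omega_k/B$ with $k>n$;
- the seeds of size greater than $n$;
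- the seeds at positions greater than $n'$.

For the last item, the contribution is $A_{\omega_1}\cdots A_{\omega_n}\binom{a}{b}$ with $0\le a\le1$ and $0\le b\le\lambda^n$, and this matrix multiplies horizontal vectors by $\lambda^n$.

Call the remaining seeds *relevant*. They have size at most $n/R$. Record the type (digit, $\mathsf g$, $\mathsf s$ or $\mathsf c$) of each of the first $(L+2)n$ symbols. This determines $n'$, the matrices involved, the relevant seeds, and the positions they read. Also record the digits in positions $\le n$ and the digits read by relevant seeds. These data determine $\pi(\omega)$ up to $O(\lambda^n)$.

At most one seed at a position $\le n$ reads beyond $n$. All but the last of the seeds in $(n,n']$ have their runs of $\mathsf s$ inside $(n,n')$. So relevant seeds read at most $3Qn/R$ digits beyond position $n$. The number of possible records is at most
$$4^{(L+2)n}N^{n+3Qn/R}=N^{(1+1/(2L))n}.\qquad∎$$

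Let $\nu$ be an invariant probability on $\Sigma$. Let $m(\omega)$ be the size of the seed at position $1$, or $0$ if there is none. Distinct seeds are disjoint, so $\sum_{k<n}\min\{m(\sigma^k\omega),t\}\le n+t$ for every $t$. Hence $\int m\,d\nu\le1$, and $m(\sigma^k\omega)=o(k)$ almost surely.

Thus $\pi_*\nu$ is carried by $K_0=\bigcup_{k}\bigcap_{n\ge k}\pi(\Sigma_n)$. Lemma 2.2 gives
$$\dim_DK\le\dim_HK_0\le\Big(1+\frac1{2L}\Big)d_0.\tag{2.4}$$

### 2.3 The lower bound

For $k\ge0$ and $m=2^k$, *block $k$* consists of the positions in $(Lm,2Lm]$. Define a random sequence by starting each block $k$ with $\mathsf g\mathsf s^m\mathsf c$, and filling all other positions with independent uniform digits. Call these digits *free*. The $\mathsf c$ of block $k$ is at position $n_k=(L+1)m+2$.

By (2.2), $x$ is an affine function of the free digits. We compute its coefficients.

Suppose $2m\in\mathcal M$ and $1\le j\le2Qm$. The $j$-th free digit of block $k+1$ is read by a seed; call it *advanced*. Through the $\mathsf c$ of block $k$ it enters $x$ with coefficient $\lambda^e$, where
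$$e=n_k+\frac{(L-1)m-2}{L}+p(2m+j).$$
Since $p\ge2$,
$$Lm<e\le Lm+4pm+pj\le2Lm.\tag{2.5}$$

This digit also enters through the earlier symbols $\mathsf c$. Passing from the $\mathsf c$ of block $i$ to that of block $i-1$ multiplies the contribution by at most $\lambda^{R2^i-(L+1)2^{i-1}}\le\lambda$. Its coefficient in the first sum of (2.2) is at most $\lambda^{e+1}$. So its total coefficient lies in $[\lambda^e,2\lambda^e]$. We call $\lambda^e$ its *place*.

Every other free digit, at position $n$, has coefficient exactly $\lambda^{n-1}/B$, which we call its place.

The places of advanced digits are even powers of $1/B$, and they are distinct by (2.5). The other places are distinct odd powers of $1/B$. So all places are distinct.

For an integer $T$, let $I_T$ be the set of free digits with place at least $\lambda^T$. Fix all digits outside $I_T$. Two different choices of the digits in $I_T$ give values of $x$ that differ by at least
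$$\lambda^T\Big(1-\frac{2(N-1)}{B-1}\Big)>\frac{\lambda^T}2,$$
as one sees by considering the largest place at which they differ. Consequently
$$\mathbb P(x\in J)\le N^{-\#I_T}\quad\text{for every interval }J\text{ of length }\lambda^T/2.\tag{2.6}$$

Let $T\in(Lm,2Lm]$, where $m=2^k\geq2$. There are at least $T-6m$ free digits in positions $\le T$, and all belong to $I_T$. In each of the following cases, $I_T$ also contains at least $8m$ digits in positions beyond $T$.

- If $T\le Lm+12pm$ and $m\in\mathcal M$, then at least $12pm$ advanced digits of block $k$ lie beyond $T$. By (2.5), their places are at least $\lambda^{Lm}$.
- If $T\ge Lm+12pm$ and $2m\in\mathcal M$, then the first $8m$ free digits of block $k+1$ belong to $I_T$, by (2.5).

In either case
$$\#I_T\ge T+2m\ge(1+1/L)T.\tag{2.7}$$

Take $\mathcal M=\{2^k:k\ge0\}$. Then (2.7) holds for all large $T$. By (2.6) and the mass distribution principle, $\dim_HK\ge(1+1/L)d_0$. Together with (2.4), this proves the dimension gap.

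Now take $\mathcal M=\{2^{k^2}:k\ge1\}$ instead. Then (2.7) holds for infinitely many $T$, so $\overline{\dim}_BK\ge(1+1/L)d_0$. Also $\Sigma_n=\Sigma$ for infinitely many $n$, so $\underline{\dim}_BK\le(1+1/(2L))d_0$. This completes the proof of Theorem A. ∎

## 3. Proof of Theorem B

Throughout this section $F$ is $C^\infty$ and $M$ is a surface. We first show that a dimension gap forces an invariant line field on $K$. Smoothness makes this field invariant to infinite order, which excludes the copying mechanism of §2. A telescoping argument then produces invariant measures of nearly full dimension.

### 3.1 Tools

We use standard properties of expanding maps [PU]. There are $\rho_0>0$ and $\kappa<1$ such that, for $z\in K$ and $m\geq 0$, the inverse branch of $F^m$ taking $F^mz$ to $z$ is defined on $B(F^mz,\rho_0)$. It is $\kappa^m$-Lipschitz and maps $K$ into $K$. Mixing implies *exactness*: for small $\rho$,
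$$F^k(K\cap B(z,\rho))=K\qquad\text{whenever }k\ge C\log(1/\rho).$$
Write $d_m(z,z')=\max_{0\le j\le m}d(F^jz,F^jz')$. When this is small, it equals $d(F^mz,F^mz')$.

A *horseshoe* on a small disc $D$ centred in $K$ is a finite family of inverse branches $g:\overline D\to D$ of iterates of $F$, with disjoint images. Summing a Bernoulli measure $\nu_0$ of a horseshoe along the orbit segments gives an ergodic measure $\nu\ge c\nu_0$ on $K$, with $c>0$. Hence $\dim\nu_0\le\dim_DK$.

For an ergodic measure $\nu$ with entropy $h$ and Lyapunov exponents $\chi_1\ge\chi_2>0$, put
$$\dim_L\nu=\min\Big\{\frac h{\chi_2},\ 1+\frac{h-\chi_2}{\chi_1}\Big\}.$$
We use three known results.

**(T1)** $\dim\nu\ge h/\chi_1$. This follows from the Brin–Katok formula [BK], because for almost every $z$ the $d_n$-diameter of $B(z,e^{-n(\chi_1+\varepsilon)})$ tends to zero.

**(T2)** $\dim_HK\le\sup_\nu\dim_L\nu$, the supremum being over ergodic measures. This is the pressure bound of [Zha, BCH], combined with the subadditive variational principle [CFH].

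**(T3)** [LPTX, Theorems C and D]. Consider a planar contracting $C^2$ iterated function system with strong separation. Assume that the two singular values of the derivatives of $n$-fold compositions separate at a uniform exponential rate. Assume also that, at some point of the attractor, the limiting most contracted direction depends on the sequence of maps applied. Then every Bernoulli measure satisfies $\dim=\dim_L$.

The first assumption of (T3) holds if all the derivatives map a fixed cone strictly into itself.

We also need a closing lemma. Let $\rho_n\to0$ with $\rho_n=e^{-o(n)}$. For $m\le n$, take a maximal $\rho_n$-separated subset of $(K,d_m)$. Assigning each point of $K$ to a nearest point of this subset gives a Borel partition $\mathcal Q_m$, which depends on $n$. It has $e^{O(n)}$ cells, each of $d_m$-diameter at most $2\rho_n$. Each $d_m$-ball of radius $\rho_n$ meets $O(1)$ cells, by a volume comparison at time $m$.

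**Lemma 3.1.** *Suppose the points of a nonempty set $Z\subset K$ lie in distinct cells of $\mathcal Q_m$. Then there are $W\subset Z$ with $\#W\ge e^{-o(n)}\#Z$, a disc $D\supset W$ of radius $\rho_n$, and a horseshoe $(g_w)_{w\in W}$ on $D$ with the following properties. All $g_w$ are branches of the same iterate $F^{m+o(n)}$, and $d_m(g_wu,w)\le\rho_n/4$ for all $u\in\overline D$.*

*Proof.* Keep a fixed proportion of $Z$ that is $\rho_n$-separated in $d_m$. A proportion $\gtrsim\rho_n^2$ of these points lies in one ball $B(z_*,\rho_n/4)$ with $z_*\in K$. Let $W$ be this subset, and let $D=B(z_*,\rho_n)$.

By exactness, for a suitable $k=O(\log(1/\rho_n))$ and every $w\in W$, some branch of $F^k$ maps $\overline D$ into $B(F^mw,\rho_n/4)$. Follow it by the branch of $F^m$ leading to $w$. The resulting images lie in $D$ and are disjoint. ∎

### 3.2 Repellers contained in curves

Suppose a nonempty relatively open part of $K$ lies in a smooth embedded curve. By exactness, this is true near every point of $K$. Since $K$ has no isolated points, it has a continuous tangent line field $TK$. As $u,u'\to z$ in $K$,
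$$\frac{d(Fu,Fu')}{d(u,u')}\to e^{\psi(z)},\qquad \psi=\log\|DF|_{TK}\|.$$
So $F|_K$ is conformal in the metric sense. By Bowen's formula [Rug], $s=\dim_HK$ is the zero of the pressure of $-s\psi$. An ergodic equilibrium state $\nu$ has dimension $h(\nu)/\int\psi\,d\nu=s$. Theorem B holds in this case.

From now on, assume that no such part of $K$ lies in a curve. Then:

**(Flatness)** *If a $C^\infty$ function on an open set $V$ vanishes on $K\cap V$, so do all its derivatives.*

Indeed, if its gradient were nonzero at a point of $K$, then $K$ would locally lie in a curve. Now apply the same argument to the partial derivatives, and continue inductively.

### 3.3 A gap forces an invariant line field

A *web* assigns to each $z\in K$ a nonempty set $\mathcal E(z)$ of lines in $T_zM$, such that:

1. $DF(z)\mathcal E(z)\subset\mathcal E(Fz)$;
2. every line in $\mathcal E(z)$ extends to a $C^\infty$ line field near $z$ whose values on $K$ belong to $\mathcal E$.

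For each integer $k$, the set $\{z:\#\mathcal E(z)\ge k\}$ is open in $K$ and forward invariant. By exactness, it is empty or equal to $K$. So a web that is finite at one point has constant finite cardinality, and is locally given by that many smooth line fields. The union of two webs is a web.

**Proposition 3.2.** *Let $\nu$ be ergodic, with $\dim_L\nu>\dim_DK$. Every weak\* neighbourhood of $\nu$ contains the orbit measure of a periodic point $p$ with the following property. Its two multipliers have different moduli, and the eigenline of the larger one belongs to a finite web.*

*Proof.* By (T1), $\chi_1>\chi_2$. Also $h>0$.

*Step 1: a horseshoe that preserves a cone.* This is Katok's construction [Kat]; compare [CPZ].

For a typical two-sided orbit $\hat z=(z_j)$, let $E^w\oplus E^s$ be the Oseledets splitting into weak and strong directions. Using a fixed finite atlas, put $A_j=DF(z_{-j})^{-1}$ and $w_j=\|A_j\cdots A_1|_{E^w}\|$. Fix $\varepsilon>0$ with $e^\varepsilon\kappa<1$. By Oseledets' theorem, there is a set $\Lambda$ of orbits, of positive measure, on which the angle at time $0$ is bounded below and
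$$\|A_j\cdots A_{i+1}\|\le Ce^{\varepsilon i}\,w_j/w_i\qquad(0\le i\le j).$$
By Egorov's theorem, we may assume that the backward Lyapunov averages and the backward empirical measures converge uniformly on $\Lambda$.

Let $g$ be the branch taking $z_0$ to $z_{-n}$. On $B(z_0,2\rho)$, the $j$-th factor of $Dg$ is $A_j+O(\rho\kappa^j)$. Expanding the product gives
$$\|Dg-A_n\cdots A_1\|\le Cw_n\Big(\prod_{j\ge1}\big(1+C'\rho\kappa^je^{\varepsilon j}\big)-1\Big)=O(\rho w_n).$$

Fix a small $\rho$. Choose $\Lambda'\subset\Lambda$ of positive measure, a disc $D$ of radius $\rho$, and coordinates of bounded distortion on $D$, so that on $\Lambda'$ we have $z_0\in\frac12D$ and $E^w,E^s$ are within $\rho$ of the two axes. If $n$ is large, and both $\hat z$ and its shift by $-n$ lie in $\Lambda'$, then $g(\overline D)\subset D$. Also $Dg$ is a scalar multiple of a matrix close to $\operatorname{diag}(1,0)$. Therefore:

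- $Dg$ maps the cone $\mathcal C=\{|v_2|\le|v_1|\}$ strictly into itself;
- $Dg$ multiplies lengths in $\mathcal C$ by $e^{-n\chi_2+o(n)}$;
- $|\det Dg|=e^{-n(\chi_1+\chi_2)+o(n)}$.

For infinitely many $n$, these orbits have measure bounded away from zero. By the Brin–Katok formula they supply at least $e^{nh-o(n)}$ distinct branches, which form a horseshoe $\mathcal G$.

Fix such an $n$, sufficiently large, and choose $g_0\in\mathcal G$. The orbit measure of its fixed point $p$ is close to $\nu$. Since $\dim_L\nu>\dim_DK$, the estimates above give:

$(*)$ If $g_0$ is replaced by two other branches, so that the result is a horseshoe strictly preserving $\mathcal C$, then that horseshoe has a fully supported Bernoulli measure with $\dim_L>\dim_DK$.

Indeed, give equal weights to the old maps and sufficiently small weights to the new ones.

*Step 2: the web.* Let $\gamma$ be the eigenvalue of $Dg_0(p)$ of larger modulus. Let $H\subset\mathcal C$ be its eigenline, and let $l$ be a corresponding left eigenvector. The Koenigs limit
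$$\xi=\lim_k\gamma^{-k}\,l(g_0^k(\cdot)-p)$$
exists in $C^\infty$. Indeed, $l(g_0u-p)-\gamma l(u-p)=O(|u-p|^2)$, so consecutive terms differ by $O(|\gamma|^{k/2})$ in each $C^q$ norm. We have $\xi\circ g_0=\gamma\xi$ and $d\xi(p)=l$, so $d\xi$ never vanishes.

Thus $S=\ker d\xi$ is a smooth $g_0$-invariant line field on $D$. The line $S(u)$ is the limiting most contracted direction of $Dg_0^k(u)$, and the images of every other line at $u$ converge to $H$. In particular, $S(p)$ is the eigenline of the larger multiplier of $F$ at $p$.

By exactness,
$$\mathcal E(z)=\{DF^m(u)S(u):\ m\ge0,\ u\in K\cap D,\ F^mu=z\}$$
is a web. It suffices to show that $\mathcal E(p)\subset\{S(p),H\}$.

Suppose that $F^mu=p$ and that $\ell=DF^m(u)S(u)$ is neither of these lines. Then $u\ne p$, since otherwise $DF^m(p)$ would commute with $Dg_0(p)$ and preserve $S(p)$. Let $f$ be the branch of $F^m$ taking $p$ to $u$, and put
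$$\tilde g=g_0^a\circ f\circ g_0^b.$$

Since $Df(p)H\neq S(u)$, we can fix $a\ge1$ so that $D(g_0^af)(p)H$ lies in the interior of $\mathcal C$. As $b\to\infty$, the set $g_0^b(\overline D)$ shrinks to $p$, and the cones $Dg_0^b\,\mathcal C$ shrink uniformly to $H$. So for large $b$, the map $\tilde g$ is a contraction that strictly preserves $\mathcal C$, and its image lies in $g_0(D)\setminus\{p\}$. For large $c$, replacing $g_0$ by $\tilde g$ and $g_0^c$ therefore gives a horseshoe as in $(*)$.

Its attractor contains $p$. At $p$, the limiting most contracted direction for $g_0^{ck}$, as $k\to\infty$, is $S(p)$. For $g_0^{ck}\circ\tilde g$ it is $Dg_0^b(p)^{-1}\ell\neq S(p)$. Now (T3) and $(*)$ give a Bernoulli measure of dimension greater than $\dim_DK$. This is a contradiction. ∎

### 3.4 Orbits along which the invariant line is strong

Let $E$ be a web with one line. Define positive continuous functions on $K$ by
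$$\beta=\log\|DF|_E\|,\qquad\alpha=\log|\det DF|-\beta.$$
Let $\alpha_m,\beta_m$ be their Birkhoff sums, and put $\tau_m=\max_{0\le t\le m}(\alpha_t-\beta_t)$. Cover $K$ by finitely many charts $(x,y)$ in which $E$ is vertical.

**Lemma 3.3.** *There are $\rho_n\to0$ with $\rho_n=e^{-o(n)}$, and $\delta_n$ with $\frac1n\log\delta_n\to-\infty$, such that the following holds. Let $z\in K$ and $m\le n$, and let $g$ be the branch taking $F^mz$ to $z$. For $u,u'\in B(F^mz,3\rho_n)$ we have, in coordinates, $g(u)-g(u')=G(u-u')$ for a matrix $G$ with*
$$|G_{11}|\asymp e^{-\alpha_m(z)},\quad|G_{12}|\le\delta_n,\quad|G_{21}|\lesssim ne^{\tau_m(z)-\alpha_m(z)},\quad|G_{22}|\asymp e^{-\beta_m(z)}.$$
*If the horizontal direction is also invariant on $K$, we may in addition require $|G_{21}|\le\delta_n$.*

*Proof.* The upper right entry of the derivative of a one-step inverse branch vanishes on $K$. By flatness, it is $O_q(\rho^q)$ within distance $\sqrt\rho$ of $K$, for every $q$. If $\varepsilon_n\to0$ slowly enough and $\rho_n=e^{-\varepsilon_nn}$, this entry is therefore superexponentially small in $n$ within distance $\sqrt{\rho_n}$ of $K$.

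On $B(F^mz,\sqrt{\rho_n})$, write $Dg$ as a product of $m$ one-step derivatives. Deleting their upper right entries changes the product by a superexponentially small amount. By bounded distortion of the scalar factors, the diagonal entries of the resulting triangular product have constant signs and have moduli comparable to $e^{-\alpha_m}$ and $e^{-\beta_m}$. Its lower left entry is
$$O\Big(\sum_{t=1}^me^{-\beta_t-(\alpha_m-\alpha_t)}\Big).$$
Average $Dg$ over the segment from $u'$ to $u$. For the last assertion, treat both off-diagonal entries in the same way. ∎

From now on, the partitions $\mathcal Q_m$ are defined with these $\rho_n$.

**Proposition 3.4.** *The set $X(E)=\{z:\liminf_n(\beta_n-\alpha_n)/n\ge0\}$ has Hausdorff dimension at most $\dim_DK$.*

The telescoping at the end of the proof adapts an idea used for carpets [McM, LG, KP].

*Proof.* Let $0<s<\dim_HX(E)$, and fix an integer $J\geq1$. By Frostman's lemma, there is a probability $\mu$ on $X(E)$ with $\mu(B(z,t))\lesssim t^s$. After restricting and normalising, we may assume that $\mu$ is supported in a small ball in one chart, and that $\tau_m=o(m)$ uniformly on its support.

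*Step 1: a chain of scales.* For $z$ in the support, put $m_0=\lfloor\theta n\rfloor$, and let $m_{j+1}$ be the least $m$ with $\alpha_m(z)\ge\beta_{m_j}(z)$. Choose the constant $\theta>0$ so that $m_0,\dots,m_J\le n/2$.

Discard all cells of the partitions $\mathcal Q_m$ with mass less than $e^{-Cn}$. For large $C$, their total mass tends to zero. By pigeonholing and passing to a subsequence of $n$, we obtain sets $Z_n$ with $\mu(Z_n)=e^{-o(n)}$ on which each $m_j$ is constant and
$$\alpha_{m_j}=a_jn+o(n),\qquad\mu(\mathcal Q_{m_j}(z))=e^{-h_jn+o(n)}\qquad(0\le j\le J).$$
Here $a_j$ and $h_j$ do not depend on $n$. For $j<J$ we have $\beta_{m_j}=a_{j+1}n+o(n)$, and $0<a_j\le a_{j+1}$.

Let $V_j$ be the largest number of cells of $\mathcal Q_{m_j}$ that meet the intersection of $Z_n$ with a vertical strip of width $e^{-a_jn}$. Passing to a further subsequence, write
$$V_j=e^{(h_j-c_j)n+o(n)}.$$
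Then $c_j\ge0$, because $\mu$ is a probability. Also $c_j\le a_j$, because $O(e^{a_jn})$ such strips cover $Z_n$.

*Step 2: a relation between consecutive scales.* Fix $j<J$ and a vertical strip of width $e^{-a_{j+1}n}$. Its intersection with $Z_n$ meets at most $V_j$ cells of $\mathcal Q_{m_j}$. By Lemma 3.3, two points of this intersection in the same cell satisfy
$$|\Delta y|\lesssim ne^{\tau_{m_j}}(|\Delta x|+\delta_n)+e^{-\beta_{m_j}}\le e^{-a_{j+1}n+o(n)}.$$
By the same lemma, each cell of $\mathcal Q_{m_{j+1}}$ meeting $Z_n$ has diameter at most $e^{-a_{j+1}n+o(n)}$.

So the cells counted by $V_{j+1}$ lie in $V_j$ balls of radius $e^{-a_{j+1}n+o(n)}$. Comparing masses gives $V_{j+1}e^{-h_{j+1}n}\le V_je^{-sa_{j+1}n+o(n)}$. That is,
$$h_j\ge sa_{j+1}+c_j-c_{j+1}.\tag{3.1}$$

*Step 3: an invariant measure from each scale.* Fix $j<J$, and write $a=a_j$, $b=a_{j+1}$, $h=h_j$, $c=c_j$. We claim that
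$$\dim_DK\ge\frac hb+c\Big(\frac1a-\frac1b\Big).\tag{3.2}$$

Choose one point of $Z_n$ in each cell of $\mathcal Q_{m_j}$ that meets $Z_n$. Lemma 3.1 gives a horseshoe $(g_w)_{w\in W}$ on a disc $D$, with $\#W\ge e^{hn-o(n)}$. By Lemma 3.3, each piece $g_w(D)$ lies within $e^{-an+o(n)}$ of $w$. Hence a vertical strip of width $e^{-an}$ meets at most $e^{(h-c)n+o(n)}$ pieces.

The matrices given by Lemma 3.3 for the maps $g_w$ satisfy
$$|G_{11}|=e^{-an+o(n)},\quad|G_{12}|\le\delta_n,\quad|G_{21}|\le e^{-an+o(n)},\quad|G_{22}|=e^{-bn+o(n)}.$$
So there are $a'=a+o(1)$ and $b'=b+o(1)$ such that, for large $n$:

1. each $g_w$ multiplies distances by at least $e^{-b'n}$;
2. if $b>a$, each $g_w$ preserves the condition $|\Delta y|\le e^{an}|\Delta x|$ on pairs of points, and for such pairs it multiplies $|\Delta x|$ by at least $e^{-a'n}$.

Fix such an $n$. Let $\nu_0$ be the uniform Bernoulli measure, and let $A$ be a set of small diameter $t$. For a word $\mathbf w\in W^k$, consider $A_{\mathbf w}=\{u\in D:g_{\mathbf w}u\in A\}$.

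By property 1, $A_{\mathbf w}$ meets at most one piece as long as
$$k<k_b:=\frac{\log(1/t)}{b'n}-O_n(1).$$
Thus $\nu_0(A)\le(\#W)^{-k_b}$. Letting $t\to0$ and then $n\to\infty$ proves (3.2) when $a=b$.

Suppose $b>a$. A pair of points in $A_{\mathbf w}$ that violates the condition in property 2 has $|\Delta x|\le e^{-an}$. A pair that satisfies it has $|\Delta x|\le e^{a'nk}t$. So $A_{\mathbf w}$ lies in a vertical strip of width $e^{-an}$ as long as
$$k<k_a:=\frac{\log(1/t)}{a'n}-O_n(1).$$
Counting the cylinders of length $k_a$ that meet $A$ gives
$$\nu_0(A)\le(\#W)^{-k_a}\,e^{((h-c)n+o(n))(k_a-k_b)}.$$
Therefore $\dim\nu_0\ge h/a-(h-c)(1/a-1/b)-o(1)$. This is (3.2).

*Step 4: telescoping.* Substituting (3.1) into (3.2) yields
$$\dim_DK\ge s+\frac{c_j}{a_j}-\frac{c_{j+1}}{a_{j+1}}\qquad(0\le j<J).$$
Average over $j$ and use $0\le c_j/a_j\le1$. We get $\dim_DK\ge s-1/J$. Since $J$ and $s$ were arbitrary, the proposition follows. ∎

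### 3.5 End of the proof

Suppose $\dim_DK<s<\dim_HK$. By (T2) and Proposition 3.2, there is a finite web, and there is a periodic point whose multipliers have different moduli. At that point every finite invariant set of lines consists of eigenlines. So every finite web has one or two lines.

In each of two cases we find a Borel set $Y$ with $\dim_HY>s$, every point of which has infinitely many *good* times.

**Case I: some web has two lines.** We first arrange that each line is invariant. Extend the unordered pair of lines continuously to a neighbourhood of $K$. Choosing one line of the pair defines a double cover of that neighbourhood, and $F$ lifts near the preimage of $K$. Periodic points are dense in this preimage. By the spectral decomposition [PU], it is a finite union of mixing repellers for an iterate of the lift. One of them has Hausdorff dimension $\dim_HK$, and its dynamical dimension is at most $\dim_DK$. Replace $K$ by this repeller.

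We now have transverse one-line webs $E$ and $E'$. Use charts in which they are vertical and horizontal. Exchanging $E$ and $E'$ exchanges $\alpha_n$ and $\beta_n$, up to $O(1)$. By Proposition 3.4, the set $Y=K\setminus(X(E)\cup X(E'))$ has dimension greater than $s$.

On $Y$, the sequence $\alpha_n-\beta_n$ changes sign infinitely often. Call $n$ good for $z$ if $|\alpha_n(z)-\beta_n(z)|\le\|\alpha-\beta\|_\infty$.

**Case II: every finite web has one line.** Let $E$ be such a web. By Proposition 3.4, for some $\delta>0$ the set
$$Y=\{z:\limsup_n(\alpha_n-\beta_n)/n>\delta\}$$
has dimension greater than $s$. Call $n$ good for $z$ if $\alpha_n(z)-\beta_n(z)=\tau_n(z)\ge\delta n$. Each point of $Y$ has infinitely many good times: whenever $\alpha_n-\beta_n\ge\delta n$, a time attaining the maximum $\tau_n$ is good.

**Both cases.** If $n$ is good for $z$, Lemma 3.3 shows that $\mathcal Q_n(z)$ lies in a rectangle with sides $O(e^{-\alpha_n})$ and $O(ne^{-\beta_n})$. Let $\mu$ be a Frostman measure of exponent $s$ on $Y$. Covering the rectangle by one large ball, or by balls of radius $e^{-\alpha_n}$, gives
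$$\mu(\mathcal Q_n(z))\le\exp\big(-\max\{s\beta_n,\ \beta_n+(s-1)\alpha_n\}+o(n)\big).$$

By the Borel–Cantelli lemma, infinitely many $n$ are good on a set of measure at least $n^{-2}$. Along a subsequence, pigeonholing gives subsets of measure $e^{-o(n)}$ on which $\alpha_n=an+o(n)$ and $\beta_n=bn+o(n)$, with $a\ge b>0$. These subsets meet at least $e^{hn-o(n)}$ cells, where
$$h=\max\{sb,\ b+(s-1)a\}.$$
The uniform Bernoulli measures on the horseshoes of Lemma 3.1 now give ergodic measures $\nu_n$ with
$$\liminf h(\nu_n)\ge h,\qquad\int\alpha\,d\nu_n\to a,\qquad\int\beta\,d\nu_n\to b.$$
The two integrals are the Lyapunov exponents of $\nu_n$.

In Case I we have $a=b$. Then (T1) gives $\liminf\dim\nu_n\ge s$, a contradiction.

In Case II we have $a>b$ and $\liminf\dim_L\nu_n\ge s$. Apply Proposition 3.2 to $\nu_n$, for large $n$. We obtain a periodic point $p$ along whose orbit the average of $\alpha$ exceeds that of $\beta$, and a finite web containing the strong eigenline at $p$. But $E(p)$ is the weak eigenline. The union of this web with $E$ is therefore a finite web with more than one line, again a contradiction. This proves Theorem B. ∎

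## 4. Proof of Theorem C

**Construction.** Let $\Sigma=\{0,1\}^{\mathbb N}$, and fix a large $m_0$. For $m\ge m_0$ put
$$\Phi_m(\omega)=2^{-m^3}\sum_{j=1}^{m^2}\omega_{m+1+j}2^{-j}\quad\text{if $\omega$ begins with }0^m1,$$
and $\Phi_m(\omega)=0$ otherwise. Let $\Phi=\sum_{m\ge m_0}\Phi_m$, and set
$$x(\omega)=\sum_{t\ge1}\omega_t3^{-t},\qquad y(\omega)=\sum_{t\ge1}2^{-t}\Phi(\sigma^{t-1}\omega).$$

The function $\Phi_m$ depends only on the first $\ell_m=m^2+m+1$ symbols. The $x$-images of cylinders of that length lie in intervals separated by gaps of length at least $3^{-\ell_m}/2$. Hence $\Phi_m=\varphi_m\circ x$, where $\varphi_m\in C^\infty(\mathbb T)$ and
$$\|\varphi_m\|_{C^q}\le C_q2^{-m^3}3^{q\ell_m}.$$
The sum $\varphi=\sum_{m\ge m_0}\varphi_m$ converges in $C^\infty$, and it tends to zero in $C^\infty$ as $m_0\to\infty$.

Let $F(x,y)=(3x,\,2y-\varphi(x))$ on $\mathbb T^2$. For large $m_0$ this map is expanding. The map $\omega\mapsto(x(\omega),y(\omega))$ conjugates $\sigma$ to $F$ on its image $K\subset[0,1/2]^2$. The set $F^{-1}(K)$ consists of six disjoint compact copies of $K$, two of which form $K$. So $K$ is a repeller for $F$ restricted to a small neighbourhood.

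**Every ergodic measure has dimension less than one.** Since $\varphi$ is Lipschitz, the image of a cylinder of length $n$ has diameter
$$O\Big(2^{-n}+\sum_{t\le n}2^{-t}3^{-(n-t)}\Big)=O(2^{-n}).$$
Thus $\dim_HK\le1$, and $\dim\nu\le h(\nu)/\log2$ for every ergodic $\nu$. It remains to consider the uniform Bernoulli measure.

If $0^m1$ occurs at position $t$, with $m\ge m_0$, call $[t,t+\ell_m-1]$ a *window*. Choose $\theta\in(0,1)$ so small that $\sum_{j\le\theta n}\binom{2n}j2^j\le2^{n/4}$ for large $n$. Take $m_0$ so large that $\sum_{m\ge m_0}\ell_m2^{-m-1}<\theta$.

By the ergodic theorem, almost surely for all large $n$, the windows starting at positions $\le n$ have total length at most $\theta n$. Their union is a subset of $[1,2n]$. This union and the symbols on it determine $y$ up to $2^{-n}$, and there are at most $2^{n/4}$ possibilities for these data. Also, $x(\Sigma)$ is covered by $O(2^{n\log2/\log3})$ intervals of length $2^{-n}$. So this measure has dimension at most $\log2/\log3+1/4<1$.

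**The set has dimension one.** Fix $k>m_0$. Consider infinite concatenations of blocks $0^k1u_1\cdots u_{k^2}$ in which $u_j=1$ whenever $k\mid j$. Let the other $k^2-k$ symbols of each block be independent fair bits.

In these sequences $0^k1$ occurs only at the starts of blocks, and $0^{k+1}$ never occurs. Put $P=k^3-k$. Through the terms $\Phi_k$, a random bit at position $i$ enters $y$ with coefficient $2^{-i-P}$. For $m<k$, the term $2^{-t}\Phi_m(\sigma^{t-1}\omega)$ is an even multiple of $2^{-t-P}$, because $m^3+m^2<P$.

Suppose two such sequences differ for the last time at position $i$. Their terms with $t>i$ agree. By the preceding paragraph, their $y$-coordinates differ by an odd multiple of $2^{-i-P}$.

So, conditionally on all symbols after position $n$, different choices of the first $n$ symbols give values of $y$ at least $2^{-n-P}$ apart. Every shorter interval therefore has probability $O_k(2^{-n(k^2-k)/\ell_k})$. The mass distribution principle gives
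$$\dim_HK\ge\frac{k^2-k}{k^2+k+1}.$$
Letting $k\to\infty$ gives $\dim_HK=1$. This proves Theorem C. ∎
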